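\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\disk{\mathbb{D}} \def\uc{\mathbb{S}^1}
\def\Yc{\mathcal{Y}} \def\Wc{\mathcal{W}} \def\Uc{\mathcal{U}}
\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\si{\sigma}
\def\ta{\theta} \def\om{\omega} \def\eps{\varepsilon}
\def\ol{\overline} \def\wh{\widehat} \def\sm{\setminus} \def\0{\varnothing}
\def\le{\leqslant} \def\ge{\geqslant}
\def\thu{\mathrm{Th}} \def\diam{\operatorname{diam}}

\begin{document}
\title[Impressions of external rays]{Impressions of external rays of complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be any polynomial with connected Julia set. Cremer and Siegel points are
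allowed, and the rational lamination may be empty. We prove that the Julia set is
locally connected at every point eventually mapped to a repelling or parabolic
cycle, and that all rational rays have degenerate impressions. Moreover, the angles
with non-degenerate impressions form a set of Hausdorff (and even packing) dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

The reader is expected to know the basic notions of complex dynamics \cite{mil}.

Let $P$ be a polynomial of degree $d\ge 2$ with connected Julia set $J$. If $J$ is
locally connected, it is a quotient of the circle of external angles. The failure of
this description is measured by the \emph{impressions} of external rays: $J$ is
locally connected exactly when all of them are \emph{degenerate}, i.e., are points.
By Beurling's theorem, the rays land outside a set of angles of dimension zero. This
says nothing about impressions, since a landing ray may have all of $J$ as its impression.

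Kiwi \cite{kiwi} proved that $J$ is locally connected at its (pre)periodic points if
$P$ has no Cremer or Siegel cycles. His tool, pairs of rational rays with a common
landing point, may be completely absent when such cycles are present. For this case
Blokh and Oversteegen \cite{bo-uni} were led to consider hypothetical \emph{red dwarf}
Julia sets, in which every impression contains the Cremer point (see also
\cite{bbco}). By \cite{bfmot}, a periodic impression is degenerate unless it contains
a Cremer point or surrounds a Siegel point. Blokh, Oversteegen and Timorin
\cite{bot21} had to remove this exception in their study of cubic polynomials with
empty rational lamination. Using the work of Dudko and Lyubich \cite{dl}, they did so
at the periodic points of an invariant quadratic-like Julia set, assuming that there
are no other Cremer or Siegel cycles.

Our purpose is to remove the exception for all polynomials, and to determine how large
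the set of non-degenerate impressions can be. We call a space \emph{locally connected
at a point} if the point has arbitrarily small connected neighborhoods (not
necessarily open). A periodic point is \emph{regular} if it is repelling or parabolic.

\begin{thm}\label{t:main}
Let $P$ be a polynomial of degree $d\ge 2$ with connected Julia set $J$.
\begin{enumerate}
\item If $z$ is eventually mapped to a regular periodic point, then every impression
containing $z$ equals $\{z\}$. Thus $J$ is locally connected at $z$, and all rays with
rational arguments have degenerate impressions.
\item The set of angles with non-degenerate impressions has packing dimension zero,
and hence Hausdorff dimension zero.
\end{enumerate}
\end{thm}

Nothing is assumed about rotation numbers, critical orbits or renormalizability.
By (2), almost every impression is a point with respect to \emph{every} ergodic
measure of positive entropy on the circle of angles. Already (1) is incompatible with
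$J$ being a red dwarf or an indecomposable continuum (cf.\ \cite{mr}).

The deep external input is the recent preprint of Dudko, Luo and Zhang \cite{dlz} on
polynomials with \emph{all} critical points on the boundary of a Siegel disk. In
Sections \ref{s:slices} and \ref{s:hedge} we carry one of its consequences over to all
polynomials by a maximum principle in the parameter space. Reductions of this kind
were used for other quantities by Zhang \cite{zh-typ} and by Buff, Ch\'eritat and
Roesch \cite{bcr}.

In Section \ref{s:spikes} we connect the resulting hedgehog to infinity by a chain of
its preimages followed by a ray. Such chains appear in \cite{bot21}. In our setting
other critical orbits may be dense in $J$, and a convergent chain is found by
counting. In Section \ref{s:args} these connections replace rational cuts. They force
the angles whose impressions meet the hedgehog to move as an irrational rotation.
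Theorem \ref{t:main} is proved in Section \ref{s:main}.

\section{Preliminaries: impressions and invariant continua}\label{s:prelim}

We assume that $P$ is monic. Let $K$ be its filled Julia set, set $\Omega=\C\sm K$, and
let $\psi:\C\sm\ol\disk\to\Omega$ be the inverse B\"ottcher map. Write $\uc=\R/\Z$ and
$\si(\al)=d\al$. The external ray with argument $\al$ is denoted by $R(\al)$. Set
$$
N_\eps(\al)=\psi(\{e^{s+2\pi i t}: 0<s<\eps,\ |t-\al|<\eps\}),\qquad
I(\al)=\bigcap_{\eps>0}\ol{N_\eps(\al)}.
$$
The continuum $I(\al)\subset J$ is the \emph{impression} of $\al$. For $z\in J$, put
$A(z)=\{\al: z\in I(\al)\}$. The set of pairs $(\al,z)$ with $z\in I(\al)$ is compact
and projects onto $J$. Since $P$ is open, we have
\begin{equation}\label{e:inv}
P(I(\al))=I(\si(\al)),\qquad \si(A(z))=A(P(z)).
\end{equation}
Passing to an iterate of $P$ or translating the coordinate does not change impressions.

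The \emph{topological hull} $\thu(X)$ of a compact set $X$ is the union of $X$ and its
bounded complementary domains. The set $X$ is \emph{full} if $X=\thu(X)$. If
$X\subset K$, then these domains lie in the interior of $K$, so that
\begin{equation}\label{e:hull}
\thu(X)\subset K,\qquad \thu(X)\cap J\subset X.
\end{equation}
By Sullivan's theorem, a forward invariant compact set $X\subset J$ is therefore full
unless it contains the boundary of a bounded periodic Fatou component.

We will use three known results.

\begin{thm}[{\cite[Theorem 7.5.2, Corollary 7.5.4]{bfmot}, \cite{bo-fix}}]\label{t:fix}
\hfill
\begin{enumerate}
\item Let $X\subset J$ be a full continuum with $P(X)=X$. If every fixed point in $X$ is
regular and all rays landing at it are fixed, then $X$ is a point.
\item If $\al$ is periodic and $\thu(I(\al))$ contains no Cremer or Siegel periodic
point, then $I(\al)$ is a point.
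\end{enumerate}
\end{thm}

\begin{thm}[\cite{ry}]\label{t:ry}
Every bounded periodic attracting or parabolic Fatou component of a polynomial is a
Jordan domain.
\end{thm}

On the boundary of such a component the first return map is a covering of degree at
least two. Hence this boundary contains infinitely many repelling periodic points.

\begin{thm}[\cite{prz}]\label{t:prz}
Let $\mu$ be an ergodic invariant probability measure on $J$ with positive Lyapunov
exponent. Then $\mu$-almost every point is accessible from $\Omega$, and hence is the
landing point of an external ray.
\end{thm}

\section{Siegel disks in parameter slices}\label{s:slices}

In this section $d\ge 3$, and $\ta$ is \emph{eventually golden}, i.e., all but finitely
many of its partial quotients equal $1$. Such numbers are dense and have bounded type.
If $f(0)=0$ and $f'(0)=e^{2\pi i\ta}$, then $Z_f$ denotes the Siegel disk of $f$ around $0$.

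\begin{thm}[\cite{zh-qd}]\label{t:zhang}
If $f$ is such a polynomial of degree between $2$ and $d$, then $\partial Z_f$ is a
quasicircle containing a critical point. Its constant depends only on $d$ and $\ta$.
\end{thm}

Say that $f$ is of \emph{Zakeri type} if it has degree $d$ and all its critical points
lie in $\partial Z_f$. The constant in the next theorem does not depend on $\ta$.

\begin{thm}[\cite{dlz}]\label{t:dlz}
There is $M=M(d)$ with the following property. If $f$ is of Zakeri type, then
$\ol{Z_f}$ lies in a closed $M$-quasidisk $\wh Z$ on which $f$ is injective and whose
interior contains no critical value of $f$.
\end{thm}

Here $\wh Z$ is the pseudo-Siegel disk $\wh Z^{-1}$ from Theorem A of \cite{dlz}. The
last clause comes from its construction as an almost invariant disk: the fjords of
$Z_f$ are filled in away from the critical values. See \cite[Section 2.1]{dlim} for an
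account of this construction in degree two.

For $b=(b_2,\dots,b_{d-1})\in\C^{d-2}$, define $f_b$ by
$$
f_b(0)=0,\qquad f_b'(z)=e^{2\pi i\ta}(1-z)(1-b_2z)\cdots(1-b_{d-1}z).
$$
Write $Z_b$ for its Siegel disk, and set $\Yc_\ta=\{b: 1\in\partial Z_b\}$.

\begin{lem}\label{l:compact}
There is $R=R(d)$ such that $Z_b\subset\{|z|<R\}$ for all $b$ and $\ta$. The curve
$\partial Z_b$ depends continuously on $b$, and $\Yc_\ta$ is compact.
\end{lem}

\begin{proof}
Set $s=\max(1,|b_2|,\dots,|b_{d-1}|)$. The maps $g(z)=sf_b(z/s)$ lie in a compact
family of non-linear polynomials that does not depend on $\ta$. Hence there is $R$ such
that every $g$ satisfies $|g|>r$ on some circle $|z|=r\le R$. If $Z_g$ met this circle,
then the smallest invariant closed subdisk of $Z_g$ meeting it would lie in
$\{|z|\le r\}$ and would have a point mapped outside. Thus $Z_b\subset\{|z|<R/s\}$. In
particular, $s\le R$ on $\Yc_\ta$.

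Let $b^n\to b$. By Siegel's theorem the disks $Z_{b^n}$ contain a common neighborhood of
$0$. By Theorem \ref{t:zhang}, their linearizing parameterizations are then
equicontinuous on $\ol\disk$. Any limit parameterizes an invariant subdisk of $Z_b$
with a critical point on its boundary, and this subdisk must be $Z_b$. This proves the
continuity, and it follows that $\Yc_\ta$ is closed.
\end{proof}

\begin{lem}\label{l:max}
Let $u$ be pluriharmonic in a neighborhood of $\Yc_\ta$. Then $\max_{\Yc_\ta}u$ equals
the supremum of $u$ over the parameters of Zakeri type.
\end{lem}

\begin{proof}
Take $\eta>0$, and let $a$ be a point where $u+\eta\|b\|^2$ attains its maximum on
$\Yc_\ta$. It suffices to show that $f_a$ is of Zakeri type. The function
$v=u+\eta\|b\|^2-\eta\|b-a\|^2$ is pluriharmonic, and $a$ is its only maximum point on $\Yc_\ta$.

Let $S$ be the set of indices $i$ with $a_i\ne0$ and $1/a_i\in\partial Z_a$. Suppose
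that $|S|<d-2$. By Lemma \ref{l:compact}, there is a small closed ball $\mathbb B$
around $a$ on which $b_i\ne 0$ for $i\in S$, while $1/b_i\notin\partial Z_b$ for $i\notin S$.

Fix $\delta>0$. Orbits are dense in $\partial Z_a$, so for $i\in S$ we can choose $n_i$
such that $x_i=f_a^{n_i}(1/a_i)$ is $\delta$-close to $1$. The equations
$$
f_b^{n_i}(1/b_i)=x_i,\qquad i\in S,
$$
define an analytic set through $a$ all of whose components have positive dimension. By
the maximum principle, it contains a point $b\in\partial\mathbb B$ with $v(b)\ge v(a)$.
The curve $\partial Z_b$ contains a critical point, which is either $1$ or $1/b_i$ with
$i\in S$. In the latter case it contains $x_i$ too. Thus $\partial Z_b$ passes within
$\delta$ of $1$.

Letting $\delta\to0$, we obtain $b\in\partial\mathbb B\cap\Yc_\ta$ with $v(b)\ge v(a)$,
a contradiction.
\end{proof}

\begin{prop}\label{p:holder}
There is $C=C(d)$ such that, for all eventually golden $\ta$ and all $b\in\Yc_\ta$,
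\begin{equation}\label{e:holder}
|x-y|^d\le C|f_b(x)-f_b(y)|\qquad\text{for } x,y\in\partial Z_b.
\end{equation}
\end{prop}

\begin{proof}
First let $f=f_b$ be of Zakeri type. By continuity, it is enough to consider distinct
$x,y\in Z_b$. Join $f(x)$ to $f(y)$ in the interior of the quasidisk $\wh Z$ by an arc
of diameter at most $C_1|f(x)-f(y)|$, where $C_1=C_1(M)$. The branch of $f^{-1}$ fixing
$0$ extends over this interior and maps the arc to an arc from $x$ to $y$. On the
latter choose points $z_0,\dots,z_d$ with $|z_k-x|=k|x-y|/d$. They are at least
$|x-y|/d$ apart and have moduli at most $3R$. Lagrange interpolation of $f-f(x)$ at
these points gives
$$
1=|f'(0)|\le C_2|x-y|^{-d}\max_k|f(z_k)-f(x)|
$$
with $C_2=C_2(d)$. This yields \eqref{e:holder} with $C=C_1C_2$.

Now fix $m\ne l$ and set $x=f_b^m(1)$, $y=f_b^l(1)$. For $b\in\Yc_\ta$ we have $x\ne y$
and $f_b(x)\ne f_b(y)$. Hence $d\log|x-y|-\log|f_b(x)-f_b(y)|$ is pluriharmonic near
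$\Yc_\ta$. By Lemma \ref{l:max}, it is at most $\log C$ on $\Yc_\ta$. It remains to
recall that the orbit of $1$ is dense in $\partial Z_b$.
\end{proof}

\section{Hedgehogs}\label{s:hedge}

In Sections \ref{s:hedge}--\ref{s:args} we assume that $d\ge3$, $P(0)=0$, and
$P'(0)=e^{2\pi i\ta}$, where $\ta$ is now an arbitrary irrational number. Choose
eventually golden numbers $\ta_n\to\ta$ and set $P_n=e^{2\pi i(\ta_n-\ta)}P$. Let $Z_n$
be the Siegel disk of $P_n$ around $0$. Let $\ga_n:\uc\to\partial Z_n$ be a positively
oriented homeomorphism with $P_n(\ga_n(t))=\ga_n(t+\ta_n)$.

Passing to a subsequence, assume that all curves $\partial Z_n$ contain the same
critical point $c$ and converge in the Hausdorff metric to a continuum $H$. We call $H$
a \emph{hedgehog} of $0$; we do not claim that it is full. Rescaling by $c$ and using
Proposition \ref{p:holder}, we get a constant $C$ such that
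\begin{equation}\label{e:holder2}
|x-y|^d\le C|P_n(x)-P_n(y)|\qquad\text{for all $n$ and } x,y\in\partial Z_n.
\end{equation}

\begin{lem}\label{l:H}
We have $c\in H\subset K$, and $P:H\to H$ is a homeomorphism. The set $H$ meets no
basin of an attracting cycle. It contains $0$ if $0$ is a Cremer point, and it contains
$\partial\Delta$ if $0$ is the center of a Siegel disk $\Delta$.
\end{lem}

\begin{proof}
Clearly, $c\in H$ and $P(H)=H$, so $H\subset K$. Injectivity follows from
\eqref{e:holder2}. Compact subsets of attracting basins remain in attracting basins of
$P_n$ for large $n$, which gives the second claim.

If an open disk lies in $Z_n$ for all large $n$, then the iterates of $P$ are bounded on
it, and so it misses $J$. Therefore, a point of $J$ belongs to $H$ unless every
connected set joining it to $0$ meets $H$ elsewhere. This covers the Cremer case and
the case $H\cap\Delta=\0$. Suppose that $H$ meets $\Delta$. Since $c\notin\Delta$, the
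set $H$ meets, and hence contains, all invariant circles of $\Delta$ close to
$\partial\Delta$. Thus $\partial\Delta\subset H$.
\end{proof}

Set $E=\ol{P^{-1}(H)\sm H}$ and $\wh E=\thu(E)$.

\begin{lem}\label{l:E}
The set $E\cap H$ is the set of critical points lying in $H$. For every $j\ge 0$, each
component of $P^{-j}(E)$ is mapped by $P^{j+1}$ onto $H$.
\end{lem}

\begin{proof}
Let $x\in H$ have local degree $k$. A point of $H\sm\{P(x)\}$ close to $P(x)$ has $k$
preimages close to $x$. Since $(P|_H)^{-1}$ is continuous, exactly one of them lies in
$H$. Hence $x\in E$ if and only if $k>1$, and in that case $P:E\to H$ is open at $x$.
Near the other points of $E$, the sets $E$ and $P^{-1}(H)$ coincide.

Thus $P^{j+1}:P^{-j}(E)\to H$ is an open map. It sends every non-empty clopen subset
onto the connected set $H$. The same then holds for components, which are nested
intersections of clopen subsets.
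\end{proof}

\begin{lem}\label{l:visits}
Every orbit visits $\wh E$ only finitely many times.
\end{lem}

\begin{proof}
By \eqref{e:hull}, an orbit in $J$ can visit $\wh E$ only at points of $E$. After the
first visit it stays in $H$, so later visits occur at critical points. Critical points
in $J$ are not periodic. This proves the lemma for orbits in $J$.

Suppose that an orbit visits $\wh E\cap U$ infinitely many times, where $U$ is a bounded
periodic Fatou component. If $U$ is parabolic, then the parabolic point lies in
$\wh E$, which contradicts the first paragraph. Otherwise $U\cap E=\0$. For attracting
$U$ this follows from Lemma \ref{l:H}. If $U$ is a Siegel disk, then a point of
$U\cap E$ is recurrent and is mapped into $H$; hence it lies in $H$ and is critical,
which is impossible. It follows that $\ol U\subset\wh E$, and the orbits of points of
$\partial U$ contradict the first paragraph.
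\end{proof}

\section{Spikes}\label{s:spikes}

\begin{dfn}
A \emph{spike} is a set $X\cup R(\be)$, where $X\subset K$ is a continuum that meets $H$
and contains the landing point of the ray $R(\be)$.
\end{dfn}

\begin{thm}\label{t:spike}
For any finite sets $F\subset K$ and $B\subset\uc$, there is a spike $X\cup R(\be)$ with
$X\cap F=\0$ and $\be\notin B$.
\end{thm}

The proof combines Lyubich's count of univalent inverse branches \cite{lyu} with a
standard count of words avoiding a sparse list (cf.\ \cite{miller}).

\begin{proof}
\textbf{Step 1.} \emph{Two continua attached to $H$.}
By Lemma \ref{l:visits}, there is $j_0$ such that, for $j\ge j_0$, the set
$P^{-j}(\wh E)$ misses the forward orbits of $F$ and of all critical points. Fix
$j_2>j_1\ge j_0$ and set $Q=P^{j_2+1}$. For $i=1,2$, let $r_i=(P|_H)^{-j_i}(c)$, and let
$Y_i$ be the component of $P^{-j_i}(\wh E)$ containing $r_i$. This is a full continuum
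in $K$ containing no critical values of iterates of $P$. Hence every component of
$Q^{-n}(Y_i)$ is mapped by $Q^n$ homeomorphically onto $Y_i$.

By Lemma \ref{l:E}, for $i,k\in\{1,2\}$ there is a point $r_{ik}\in Y_i\cap P^{-j_i}(E)$
with $Q(r_{ik})=r_k$. We claim that $r_{1k}\ne r_{2k}$. Otherwise the $P^{j_2}$-image of
this point lies in $H\cap E$ and is critical. Then $r_k\in Y_k$ is a critical value, a
contradiction.

\textbf{Step 2.} \emph{A binary tree of continua.}
For a word $w=w_1\dots w_n$ in the letters $1,2$, let $w'$ (resp., $w^-$) be $w$ without
its first (resp., last) letter. For $n\ge2$, define inductively $Y_w$ as the component of
$Q^{-1}(Y_{w'})$ containing $r_w$. Here, for $n\ge3$, the point $r_w$ is the unique point
of $Y_{w^-}$ with $Q(r_w)=r_{w'}$. Thus $Y_w$ is a component of $Q^{1-n}(Y_{w_n})$ and
misses $F$. Moreover, $r_w\in Y_w\cap Y_{w^-}$ is the only point of $Y_w$ mapped to
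$r_{w_n}$ by $Q^{n-1}$.

We claim that $Y_{1w}\cap Y_{2w}=\0$ for every non-empty word $w$. Otherwise these two
components coincide, and so $r_{1w}=r_{2w}$. For $n=1$ this contradicts Step 1. For $n>1$
it shows that $Y_{1w^-}$ meets $Y_{2w^-}$, and we use induction. Applying iterates of
$Q$, we conclude that \emph{distinct words of the same length with the same last letter
give disjoint continua}.

\textbf{Step 3.} \emph{Convergent chains.}
Let $\kappa$ be the number of critical values of $Q$. Fix $\ell$ with
$2\kappa\sum_{n>\ell}(2/3)^{n-1}\le1/4$. Choose bounded Jordan domains $D_i\supset Y_i$
without critical values of $Q^\ell$. Let $D_w$ be the component of $Q^{1-n}(D_{w_n})$
containing $Y_w$. All these domains lie in a fixed disk. Call $w$ \emph{univalent} if
$Q^{n-1}$ is univalent on $D_w$. By Step 2, the domains $D_w$ of univalent words with a
given length and last letter are pairwise disjoint.

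Set $\rho=\sqrt{4/5}$. By the Koebe theorem, $(\diam Y_w)^2$ is at most a constant times
the area of $D_w$ for univalent $w$. Hence at most $C_1(5/4)^n$ univalent words of length
$n$ satisfy $\diam Y_w>\rho^n$. Fix $\ell'$ with
$C_1\sum_{n>\ell'}(5/4)^n(2/3)^{n-1}\le1/4$. Call a univalent word $w$ of length $n$
\emph{forbidden} if
\begin{itemize}
\item $D_w$ contains a critical value of $Q$, or
\item $n>\ell'$ and $\diam Y_w>\rho^n$.
\end{itemize}
There are at most $2\kappa$ words of the first kind of each length, and none of length
at most $\ell$. Thus the numbers $m_n$ of forbidden words of length $n$ satisfy
$\sum m_n(2/3)^{n-1}\le1/2$.

Let $s_n$ be the number of words of length $n$ without forbidden subwords, with $s_0=1$.
If adding a letter to such a word creates a forbidden subword, then this subword is a
suffix. By induction,
$$
s_{n+1}\ge 2s_n-\sum_{k=1}^{n+1}m_ks_{n+1-k}
\ge\Big(2-\sum_k m_k(2/3)^{k-1}\Big)s_n\ge\frac32 s_n .
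$$
Hence the compact shift-invariant set $\Sigma$ of infinite sequences without forbidden
subwords is non-empty.

If $w'$ is univalent and not forbidden, then $w$ is univalent. So all subwords of any
$\xi\in\Sigma$ are univalent, and $\diam Y_{\xi_1\dots\xi_n}\le\rho^n$ for $n>\ell'$.
Since consecutive continua intersect, they converge to a point $x(\xi)\in K$, and
\begin{equation}\label{e:chain}
|r_{\xi_1\dots\xi_n}-x(\xi)|\le C_2\rho^n,\qquad
|(Q^{n-1})'(r_{\xi_1\dots\xi_n})|\ge C_2^{-1}\rho^{-n}.
\end{equation}
The second inequality again follows from the Koebe theorem. The map $\xi\mapsto x(\xi)$
is continuous and semiconjugates the shift with $Q$.

\textbf{Step 4.} \emph{An accessible limit point.}
Let $\mu$ be the image under this map of any ergodic measure on $\Sigma$. For $T>0$, the
function $\varphi_T=\max(\log|Q'|,-T)$ is Lipschitz on $K$. The $Q^k$-image of
$r_{\xi_1\dots\xi_n}$ is $r_{\xi_{k+1}\dots\xi_n}$, which is $C_2\rho^{n-k}$-close to
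$Q^k(x(\xi))$. Thus, by \eqref{e:chain},
$$
\sum_{k=0}^{n-2}\varphi_T(Q^k(x(\xi)))\ge n\log(1/\rho)-O(1),
$$
and so $\int\varphi_T\,d\mu\ge\log(1/\rho)$. Letting $T\to\infty$, we see that $\mu$ has
positive Lyapunov exponent. In particular, it is carried by $J$. By Theorem
\ref{t:prz}, we can fix $\xi\in\Sigma$ such that a ray lands at $x=x(\xi)\in J$.

\textbf{Step 5.} \emph{The spike.}
For a word $u$ of length $k$, the continua $Y_{u\xi_1\dots\xi_n}$ form a chain of
pullbacks of the continua $Y_{\xi_1\dots\xi_n}$. Hence they converge to a point
$x_u\in Q^{-k}(x)$, at which a ray lands too. By Step 2, the number of words $u$ of
length $k$ giving the same point $x_u$ is at most the local degree of $Q^k$ at $x_u$.
These degrees are bounded, since an orbit in $J$ passes through each critical point at
most once. Thus there are infinitely many distinct points $x_u$.

Choose one that neither belongs to $F$ nor is the landing point of a ray with argument
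in $B$. Let $X$ be the union of $\{x_u\}$ and the sets $Y_w$ over all non-empty prefixes
$w$ of $u\xi$. This is a continuum in $K\sm F$ containing $r_1$ or $r_2$, which lie in $H$.
\end{proof}

\section{Hedgehog arguments}\label{s:args}

Spikes prevent impressions from running along the hedgehog. The next lemma makes this
precise in terms of the curves $\partial Z_n$. Distances between parameters are measured in $\uc$.

\begin{lem}\label{l:crosscut}
For any finite sets $F\subset K$, $B\subset\uc$ and any $\delta>0$, there is $\eps_0>0$
with the following property. Let $L$ be a compact subset of the union of the closed
$\eps_0$-disks around points of $F$ and the rays with arguments $\eps_0$-close to $B$.
Then, for all large $n$, if a curve in $L$ joins $\ga_n(t)$ to $\ga_n(t')$ and otherwise
avoids $\ol{Z_n}$, then $|t-t'|\le\delta$.
\end{lem}

\begin{proof}
Choose $m$ so that the points $j\ta$, $0\le j\le m$, meet every arc of length
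$\delta/2$. Apply Theorem \ref{t:spike} to $\bigcup_{j\le m}P^j(F)$ and
$\bigcup_{j\le m}\si^j(B)$, and let $\Xi$ be the resulting spike. The closed set
$\bigcup_{j\le m}P^{-j}(\Xi)$ misses $F$. It meets $\Omega$ in finitely many rays, whose
arguments are not in $B$. So it misses $L$ if $\eps_0$ is small.

Therefore $\Xi$ has a connected open neighborhood $V$ that misses $P_n^j(L)$ for all
$j\le m$ and all large $n$. Since $\Xi$ meets $H$, the curve $\partial Z_n$ meets $V$ for
large $n$. Hence $V$ contains a curve from some point $\ga_n(s)$ to infinity that
otherwise avoids $\ol{Z_n}$. Lift this curve under $P_n^j$, starting at
$\ga_n(s-j\ta_n)$. The lifts tend to infinity and miss $L$. They meet the invariant set
$\ol{Z_n}$ only at their initial points.

If $t\ne t'$, then the given curve contains a crosscut of $\C\sm\ol{Z_n}$ with the same
endpoints. It separates from infinity one of the two arcs of $\partial Z_n$ between
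these endpoints. That arc contains none of the points $\ga_n(s-j\ta_n)$, $j\le m$. Hence
its parameter length is at most $\delta$ for large $n$.
\end{proof}

Let $A_H$ be the set of angles whose impressions meet $H$. It is closed and forward
invariant. Let $A'_H\subset A_H$ be the $F_\si$-set of angles whose impressions contain a
non-critical point of $H$. Every orbit in $A_H$ eventually stays in $A'_H$, since
critical points in $J$ are not periodic.

\begin{dfn}
Angles $\al$ and $\be$ are \emph{chained} (off $H$) if there are angles
$\al=\al_0,\dots,\al_k=\be$, where $k\ge0$, and points
$z_i\in I(\al_{i-1})\cap I(\al_i)$, $1\le i\le k$, none of which lies in $H$.
\end{dfn}

\begin{prop}\label{p:tau}
There is a map $\tau:A_H\to\uc$ with the following properties.
\begin{enumerate}
\item If $\al,\be\in A_H$ are chained, then $\tau(\al)=\tau(\be)$.
\item If $\al\in A'_H$, then $\tau(\si(\al))=\tau(\al)+\ta$.
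\item If $\tau(\al_1),\tau(\al_2),\tau(\al_3)$ are distinct, then they have the same
cyclic order as $\al_1,\al_2,\al_3$.
\end{enumerate}
\end{prop}

We call $\tau(\al)$ the \emph{hedgehog argument} of $\al$.

\begin{proof}
Fix a free ultrafilter $\Uc$ on the positive integers. Note that a continuum that misses
$H$ and meets $\Omega$ also misses $\ol{Z_n}$ for large $n$, since it can be joined to
infinity off $H$.

Let $y\in I(\al)\cap H$, and let $D$ be the open $\eps$-disk around $y$. An
\emph{$\eps$-approach} to $(\al,y)$ consists of a point $z\in N_\eps(\al)\cap D$ and, for
all large $n$, a curve $\Gamma_n\subset D$ from $z$ to a point $\ga_n(t_n)$ that otherwise
avoids $\ol{Z_n}$. Approaches exist, because $\partial Z_n$ meets $D$ for large $n$. The
\emph{value} of the approach is $\lim_\Uc t_n$.

(1) Let $\al,\be$ be chained through the angles $\al_i$ and the points $z_i$. Take
$\eps$-approaches to $(\al,y)$ and $(\be,y')$, with $\eps$ small. Their initial points can
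be joined by a fixed curve that passes through the connected sets $N_\eps(\al_i)$ and the
$\eps$-disks around the points $z_i$. This curve misses $H$, and hence misses $\ol{Z_n}$
for large $n$. Add the curves of both approaches to it, and apply Lemma \ref{l:crosscut}
with $F=\{y,y',z_1,\dots,z_k\}$ and $B=\{\al_0,\dots,\al_k\}$. For any $\delta>0$, we see
that the two values differ by at most $\delta$ once $\eps$ is small enough.

Taking $\al=\be$ shows that the values of $\eps$-approaches to $(\al,y)$ have a limit as
$\eps\to0$, which does not depend on $y$. Define $\tau(\al)$ as this limit. Claim (1) follows.

(2) Let $y\in I(\al)\cap H$ be non-critical. All maps $P_n$ are injective on a fixed
neighborhood of $y$. Take an $\eps$-approach to $(\al,y)$ with $\eps$ small. Suppose that
$x\in\Gamma_n$ and $P_n(x)\in\partial Z_n$. Then $P_n(x)=P_n(x')$ for some
$x'\in\partial Z_n$. By \eqref{e:holder2}, the point $x'$ is $O(\eps^{1/d})$-close to
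$\ga_n(t_n)$. Hence $x'=x$, and $x$ is the endpoint of $\Gamma_n$.

Thus, for large $n$, the curve $P_n(\Gamma_n)$ avoids $\ol{Z_n}$ except at its endpoint
$\ga_n(t_n+\ta_n)$. Precede it by the segment from $P(z)$ to $P_n(z)$. We obtain an
$O(\eps)$-approach to $(\si(\al),P(y))$ whose value is larger by $\ta$.

(3) Take $\eps$-approaches to $(\al_i,y_i)$ for $i=1,2,3$. Extend each of them to infinity
along the external ray through its initial point. The three pieces of rays are disjoint,
so two extended curves can meet only in the $\eps$-disks around the points $y_i$. If they
meet, then Lemma \ref{l:crosscut} shows that the parameters of their endpoints are close.
As the numbers $\tau(\al_i)$ are distinct, the three curves are disjoint for small $\eps$
and $\Uc$-almost all $n$. Disjoint curves from $\partial Z_n$ to infinity have the same
cyclic order at both ends.
\end{proof}

\begin{cor}\label{c:rot}
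\hfill
\begin{enumerate}
\item If $\al\in A_H$ and $k\ge1$, then $\si^n(\al)$ and $\si^{n+k}(\al)$ are not chained
for large $n$. In particular, $A_H$ contains no periodic angles.
\item If $\nu$ is an ergodic $\si$-invariant probability measure of positive entropy,
then $\nu(A_H)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) For large $n$, the hedgehog arguments of these angles differ by $k\ta\notin\Z$.

(2) Suppose that $\nu(A_H)>0$. Then $\nu(A_H)=1$, and $\nu(A'_H)=1$ by the Poincar\'e
recurrence theorem. The map $\tau$ takes infinitely many values. Together with
Proposition \ref{p:tau}(3), this shows that each level set of $\tau$ is the intersection
of $A_H$ with a (possibly degenerate) arc, and that these arcs can be chosen pairwise
disjoint. So only countably many level sets have more than one point.

Each level set is visited finitely many times by every orbit in $A_H$, and hence has
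measure zero. Thus $\tau$ is injective on a set of full measure. By Proposition
\ref{p:tau}(2), so is $\si$. Then $\nu$ has zero entropy, a contradiction.
\end{proof}

\section{Main theorem}\label{s:main}

Replacing $P$ with an iterate, assume that $d\ge3$ and that all Cremer and Siegel
periodic points are fixed. Choose a hedgehog for each of them.

\subsection{Periodic points}

\begin{proof}[Proof of Theorem \ref{t:main}\,(1)]
\textbf{Step 1.} \emph{Periodic angles have degenerate impressions.}
Suppose that $\thu(I(\al))$ contains a Cremer or Siegel point. By \eqref{e:hull}, the set
$I(\al)$ then contains this Cremer point or the boundary of this Siegel disk. By Lemma
\ref{l:H} it meets a hedgehog, so $\al$ is not periodic by Corollary \ref{c:rot}(1). Now
apply Theorem \ref{t:fix}(2).

\textbf{Step 2.} Let $q$ be a regular periodic point. Passing to a further iterate, assume
that $q$ and all rays landing at $q$ are fixed. Set
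$$
X=\bigcup_{\al\in A(q)}I(\al).
$$
This is a continuum, and $P(X)=X$ by \eqref{e:inv}. \emph{We claim that $X$ meets no
hedgehog $H$.} Indeed, $q\notin H$, because $A(q)$ contains a periodic angle. Hence any
two angles in $A(q)$ are chained off $H$. As $A(q)$ is invariant, Corollary
\ref{c:rot}(1) gives $A(q)\cap A_H=\0$.

\textbf{Step 3.} \emph{The continuum $X$ is full.} Otherwise it contains the boundary of a
bounded periodic Fatou component $U$. By Step 2, the component $U$ is not a Siegel disk,
so Theorem \ref{t:ry} applies. Take two repelling periodic points in $\partial U\sm\{q\}$.
Join them by an arc in $U$, and add a periodic ray landing at each of them. The resulting
curve divides the plane into two parts, each containing an arc of $\partial U$.

By Step 1, the arguments of the two rays are not in $A(q)$. So for $\al\in A(q)$ and small
$\eps$, the set $N_\eps(\al)$ lies in the part containing $q$. Then $X$ lies in the closure
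of this part and cannot contain $\partial U$.

\textbf{Step 4.} \emph{We have $X=\{q\}$.} By Step 2, all fixed points in $X$ are regular.
Suppose that a non-fixed ray lands at a fixed point $p\in X$, so that $p\ne q$. The rays
landing at $p$ divide the plane into sectors, and near $p$ the map $P$ moves each sector
to a different one. As in Step 3, the set $X\sm\{p\}$ lies in the sector containing $q$.
It accumulates at $p$, which contradicts the invariance of $X$. Thus Theorem
\ref{t:fix}(1) applies.

\textbf{Step 5.} Let $P^k(z)=q$ and $z\in I(\al)$. By \eqref{e:inv} and Step 4, the
continuum $I(\al)$ lies in the finite set $P^{-k}(q)$, so $I(\al)=\{z\}$. Thus $A(z)$ is
the finite set of arguments of rays landing at $z$. Consider the union of the impressions
of all angles at distance at most $\eps$ from $A(z)$. It is a continuum, it contains a
neighborhood of $z$ in $J$, and it shrinks to $z$ as $\eps\to0$. Finally, every rational
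ray lands at a point eventually mapped to a regular periodic point.
\end{proof}

\subsection{Impressions through a given point}

\begin{prop}\label{p:null}
Let $\nu$ be an ergodic $\si$-invariant probability measure of positive entropy. Then
$\nu(A(z))=0$ for every $z\in J$.
\end{prop}

\begin{proof}
Suppose that $\nu(A(z))=a>0$. By \eqref{e:inv}, we have $\nu(A(P^n(z)))\ge a$ for all $n$,
so two of these sets intersect. Replacing $z$ with an iterate, we find $Q=P^k$ with
$A(z)\cap A(Q(z))\ne\0$. Let $W$ be the limit set of the $Q$-orbit of $z$. The set $A(w)$
depends upper semicontinuously on $w$. Hence
\begin{equation}\label{e:W}
\nu(A(w))\ge a\quad\text{and}\quad A(w)\cap A(Q(w))\ne\0\qquad\text{for all }w\in W.
\end{equation}

Let $X$ be the union of all impressions that meet $W$. It is compact, and $Q(X)=X$ by
\eqref{e:inv}. By \eqref{e:W}, the points $w$ and $Q(w)$ lie in the same component of $X$.
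A limit set cannot be split into two non-empty disjoint closed invariant sets. Therefore
$X$ is connected.

The set $X$ contains no regular periodic point $q$. Otherwise $q\in W$ by Theorem
\ref{t:main}(1), and the finite set $A(q)$ has positive measure, whereas $\nu$ has no atoms.

The set $X$ meets no hedgehog $H$. Indeed, $W\cap H=\0$ by \eqref{e:W} and Corollary
\ref{c:rot}(2). Let $w\in W$ and $\al\in A(w)$. By \eqref{e:W}, for every $n$ the angles
$\si^{nk}(\al)$ and $\si^{(n+1)k}(\al)$ are chained through the points $Q^n(w)$ and
$Q^{n+1}(w)$. So $\al\notin A_H$ by Corollary \ref{c:rot}(1).

Consequently, $X$ contains neither a periodic point nor the boundary of a bounded periodic
Fatou component. In particular, $X$ is full. By Theorem \ref{t:fix}(1) applied to $Q$, it
is a single point. This point is periodic, a contradiction.
\end{proof}

\subsection{Dimension}

Identify angles with their base $d$ expansions $\om=\om_0\om_1\dots$; the ambiguity of
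countably many expansions plays no role. A word $C$ of length $L$ is identified with a
closed arc of length $d^{-L}$. Given a closed set $A\subset\uc$, call $C$ \emph{bad} if it
meets $A$ and \emph{good} otherwise.

For a probability distribution $m$ on words of length $L+1$, define
$$
\Phi_L(m)=-\sum_{C\text{ bad}}\ \sum_{a=0}^{d-1}m(aC)\log\frac{m(aC)}{\sum_{a'} m(a'C)}.
$$
This is the contribution of the bad words to the conditional entropy of a digit given the
next $L$ digits. The function $\Phi_L$ is continuous and concave. We apply it to
shift-invariant probability measures via their marginals.

\begin{lem}\label{l:entropy}
Let $A=\bigcup_{z\in F}A(z)$, where $F\subset J$ is finite. Then $\Phi_L(\nu)\to0$ as
$L\to\infty$, uniformly over all shift-invariant probability measures $\nu$.
\end{lem}

\begin{proof}
As $L$ grows, the conditioning is refined and the union of the bad arcs decreases to $A$.
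So $\Phi_L(\nu)$ decreases. By the martingale convergence theorem, its limit is the
integral, over the event $\om_1\om_2\ldots\in A$, of the conditional entropy of $\om_0$
given $\om_1\om_2\dots$.

Split $\nu$ into two parts carried by disjoint invariant sets, formed by the ergodic
components of zero and of positive entropy. The integrand vanishes almost everywhere for
the first part. The event has measure zero for the second part by Proposition
\ref{p:null}. Hence the limit is zero. Uniformity follows from Dini's theorem on the
compact space of invariant measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}\,(2)]
Fix a large integer $\ell$. For each critical value $v$ of $P^\ell$, take the point $v$
itself if $v\in J$, and a boundary point of its Fatou component otherwise. Let $F\subset J$
be the finite set thus obtained. Define good and bad words by means of
$A=\bigcup_{z\in F}A(z)$. By Lemma \ref{l:entropy}, fix $L$ with $\Phi_L(\nu)\le1/\ell$ for
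all invariant $\nu$.

\textbf{Step 1.} \emph{Pullbacks of good words.}
For a good word $C$ of length $L$ and a word $u$ of length $i\ge0$, let $S_u(C)$ be the
closure of
$$
\psi(\{e^{s+2\pi\sqrt{-1}\,t}: 0<s\le d^{-i},\ t\in uC\}).
$$
Write $S(C)$ if $u$ is empty. The continuum $S_u(C)$ contains the impressions of all angles
in $uC$, and $P^i$ maps it onto $S(C)$.

Since $C$ is good, $S(C)$ misses $F$. The set $\Omega\sm S(C)$ is connected and unbounded,
so $\thu(S(C))$ misses $F$ as well. It then misses all critical values of $P^\ell$. Choose
a bounded Jordan domain $D(C)\supset S(C)$ without such critical values. Let $D_u(C)$ be
the component of $P^{-i}(D(C))$ containing $S_u(C)$. Call it \emph{univalent} if $P^i$ is
univalent on it.

A univalent domain $D_u(C)$ determines $u$: it contains a single $P^i$-preimage of a given
point of $S(C)\cap\Omega$ with argument interior to $C$, and the argument of this preimage
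is interior to $uC$. Thus, for given $C$ and $i$, the univalent domains of distinct words
are disjoint.

\textbf{Step 2.} \emph{A non-degenerate impression has a predictable expansion.}
Let $I(\om)$ be non-degenerate, and set $C_j=\om_j\dots\om_{j+L-1}$. We claim that there are
only finitely many $j$ such that $C_j$ is good and $D_{\om_0\dots\om_{j-1}}(C_j)$ is univalent.

Otherwise this happens infinitely often with the same word $C_j=C$. The corresponding
branches $h_j$ of $P^{-j}$ on $D(C)$ are uniformly bounded. Their limit functions are
constant: a non-constant limit would give a neighborhood of a point of $J$ mapped into
$D(C)$ by infinitely many iterates of $P$. Since $I(\om)\subset h_j(S(C))$, this impression
is a point, a contradiction.

Let $\Lambda_k$ be the set of $\om$ for which no such $j\ge k$ exists. By the claim, the
sets $\Lambda_k$ cover all angles with non-degenerate impressions.

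Let $\om\in\Lambda_k$, and let $C_j$ be good with $j\ge k$. Take the largest $i$ such that
$D_u(C_j)$ is univalent for $u=\om_{j-i}\dots\om_{j-1}$. Then $\ell\le i<j$, and $D_u(C_j)$
contains a critical value $v$ of $P$. By Step 1, \emph{the data $C_j$, $i$, $v$ determine
the word $u$}. Call the interval of indices $[j-i,j)$, labeled by $v$, the \emph{block}
ending at $j$.

\textbf{Step 3.} \emph{Counting.}
Let $\Wc_n$ be the set of initial words of length $n+L$ of elements of $\Lambda_k$. Read
such a word from right to left, starting with $j=n$. If $j\ge k$ and $C_j$ is good, record
the block ending at $j$ and move to its left end. Otherwise move to $j-1$.

This produces a system $\mathcal S$ of disjoint labeled blocks of length at least $\ell$.
The number of possible systems is at most
$$
\sum_{r\le n/\ell}\binom{n+1}{r}^2d^{\,r}\le e^{n\eps_\ell+o(n)},
\qquad\text{where }\eps_\ell\to0\text{ as }\ell\to\infty.
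$$
If $k\le j\le n$ and $C_j$ is good, then $j-1$ belongs to a block of $\mathcal S$. By Step
2, the digit $\om_{j-1}$ is then determined by $\mathcal S$ and the digits to its right.

Choose a word in $\Wc_n$ uniformly at random, and let $m_j$ be the distribution of
$\om_{j-1}C_j$. Apply the chain rule for entropy, revealing first $\mathcal S$ and then the
digits from right to left. For $j\ge k$, the digit $\om_{j-1}$ contributes nothing when
$C_j$ is good. When $C_j$ is bad, its contribution can only increase if we condition on
$C_j$ alone. Hence
$$
\log|\Wc_n|\le n\eps_\ell+o(n)+(L+k)\log d+\sum_{j=1}^n\Phi_L(m_j).
$$

By concavity, the last sum is at most $n\Phi_L(\ol m_n)$, where
$\ol m_n=\frac1n\sum_{j=1}^n m_j$. Any limit of the distributions $\ol m_n$ has equal
marginals on the first $L$ and the last $L$ digits. It is therefore a marginal of a
shift-invariant (Markov) measure. By the choice of $L$,
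$$
\limsup_{n\to\infty}\frac1n\log|\Wc_n|\le\eps_\ell+\frac1\ell .
$$

Thus the angles with non-degenerate impressions are covered by countably many sets
$\Lambda_k$ of upper box dimension at most $(\eps_\ell+1/\ell)/\log d$. This number bounds
their packing dimension, and it tends to $0$ as $\ell\to\infty$.
\end{proof}

\end{document}
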